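# Separating stable rationality, retract rationality and decomposition of the diagonal over ℂ

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth projective complex sixfolds that are retract rational but not stably rational. They are not even direct factors of rational varieties. We also construct a complex fourfold, defined over ℚ, that has unirational parametrizations of degrees 2 and 3 but is not retract rational. In both cases, specialization transfers to ℂ an obstruction that lives over a non-closed field.

## 1. Introduction

A variety $X$ is *retract rational* (Saltman [Sa]) if the identity of some dense open subset of $X$ factors through an open subset of an affine space.

For a projective scheme $Z$ over a field $L$, *R-equivalence* on $Z(L)$ is generated by identifying the points of $\varphi(\mathbb P^1(L))$ for each $L$-morphism $\varphi:\mathbb P^1_L\to Z$. A smooth projective variety $X$ is *universally R-trivial* if $X(L)/R$ is a single point for every extension $L$ of the ground field. In characteristic zero this is equivalent to $\mathbb A^1$-connectedness [AM].

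For smooth projective varieties one has (see the introduction of [CT])
$$\text{stably rational}\Rightarrow\text{retract rational}\Rightarrow\text{universally R-trivial}\Rightarrow\text{universally }CH_0\text{-trivial}.$$
The last property is equivalent to an integral Chow decomposition of the diagonal [ACTP].

### Previously known results

Over some non-closed fields there are tori that are retract rational but not stably rational (Endo–Miyata [EM], Saltman [Sa]). Whether a retract rational, stably irrational variety exists over an algebraically closed field has remained open; see [LS, §1] and [Sch, §1]. Obstructions to a decomposition of the diagonal cannot decide this, because they vanish on retract rational varieties.

Some complex surfaces of general type are universally $CH_0$-trivial [ACTP, Vo]. Among rationally connected varieties, Voisin [Vo] found universally $CH_0$-trivial smooth cubic threefolds, which are irrational. Yang–Yu–Zhu [YYZ] found irrational varieties with unirational parametrizations of coprime degrees. Following [Vo, p. 1620], they ask whether such a variety can fail to be stably rational [YYZ, Question 1.4]. To my knowledge, no rationally connected complex variety with a decomposition of the diagonal was known to be stably irrational.

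### New results

Let $K=\mathbb C(x,y)$ and $E=K[\theta]/(\theta^5+x\theta+y)$. For $z=z_0+z_1\theta+\dots+z_4\theta^4$, define $e_i\in\mathbb Z[x,y,z_0,\dots,z_4]$ by
$$N_{E/K}(\xi+z)=\sum_{i=0}^5e_i\,\xi^{5-i}.$$
For $a,b\in\mathbb C$, let $X_{a,b}\subset\mathbb A^7$ be the hypersurface
$$e_4+d\,e_2+d^2=0,\qquad d=(y^2-x^3-a)(y^2-x^3-b).$$

**Theorem A.** *Let $a,b\in\mathbb C$ be algebraically independent over $\mathbb Q$.*

1. *The sixfold $X_{a,b}$ is retract rational.*
2. *It is not stably rational. More strongly, $X_{a,b}\times X'$ is not stably rational for any complex variety $X'$.*
3. *If $a_1,b_1,\dots,a_r,b_r$ are algebraically independent, the products $\prod_i X_{a_i,b_i}^{\,n_i}$, for $(n_i)\in\mathbb N^r$, are pairwise not stably birational.*

For the second result, put
$$P(x)=x^3-3px-2q,\qquad \Delta=p^3-q^2,\qquad g=p^3+q^2-1.$$
For $t\in\mathbb C^*$, let $Y_t\subset\mathbb A^5$, with coordinates $(p,q,x,y,z)$, be the hypersurface
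$$y^2-\Delta z^2=g\,(g^2-t^2)\,P(x)\,P(x+t).$$

**Theorem B.** *Let $t$ be a prime number $\ge5$ or a transcendental number. Let $Y$ be a smooth projective complex model of the fourfold $Y_t$.*

1. *There are dominant rational maps $\mathbb P^4\dashrightarrow Y$ of degrees 2 and 3. Hence $Y$ has an integral Chow decomposition of the diagonal.*
2. *$Y$ is not universally R-trivial. Hence it is not $\mathbb A^1$-connected, not retract rational and not stably rational.*

The properties in Theorem A are birational, so they hold for smooth projective models. Products with projective spaces give examples of both kinds in every higher dimension. I do not know whether the dimensions 6 and 4 are minimal, or whether universal R-triviality implies retract rationality.

### The method

The starting point is Colliot-Thélène's argument in [CT, §3]. He degenerates a cubic hypersurface to a singular variety of Châtelet type over a non-closed field. The singular locus has no rational points, so an arithmetic invariant of the smooth locus respects R-equivalence. Specialization carries this obstruction back to the generic fibre.

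That argument needs a non-closed residue field, and its conclusion disappears over the algebraic closure. We produce the non-closed field inside a complex variety. Our varieties are fibred over a plane, and the plane degenerates to two surfaces meeting along an elliptic curve $B$. Rational curves cannot move along $B$. The function field of $B$ therefore behaves like a ground field, and enlarging the constants does not destroy its arithmetic.

For Theorem B we then run Colliot-Thélène's argument, with his Châtelet surface. Trapping rational curves over an elliptic curve also occurs, over $\mathbb Q(t)$, in [Ko2, Example 24]. The shape of our equation is inspired by the conic bundles of [CTC] and [BCTSS].

For Theorem A we replace R-equivalence by the motivic volume of Nicaise–Shinder [NS]. As in Nicaise–Ottem [NO2], the obstruction sits on the intersection of two components. It comes from the norm-one torus of a quintic extension with group $S_5$, which is known to be retract rational [CTS3] and stably irrational [LB]. Four-dimensional tori with these properties are classified in [HY]. We prove directly the facts about these tori that we need.

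Theorem A is proved in §§2–4. Theorem B is proved independently in §5.

## 2. The sixfold is retract rational

Let $F$ be a field of characteristic zero, $A/F$ a field extension of degree 5, and $d\in F^*$. Write $A[\delta]$ for the quadratic algebra with $\delta^2=d$, and $w\mapsto\bar w$ for its involution $\delta\mapsto-\delta$. Define $F$-tori
$$U_d=\{w\in A[\delta]: w\bar w=1\},\qquad T_d=\{w\in U_d: N(w)=1\},$$
where $N=N_{A[\delta]/F[\delta]}$.

Over $\bar F$ we have $U_d=\mathbb G_m^5$ and $T_d=\{w_1\cdots w_5=1\}$. The torus $T_1$ is the norm-one torus of $A/F$. The torus $T_d$ is its quadratic twist by $d$ with respect to $w\mapsto w^{-1}$. In particular, it depends only on $d$ modulo squares.

**Lemma 2.1.** *The hypersurface $X_{a,b}$ is integral. Its generic fibre over $\mathbb A^2_{x,y}$ is birational to the torus $T_d$ attached to $E/K$.*

*Proof.* Consider the Cayley map $z\mapsto(z+\delta)/(z-\delta)$ from the affine space underlying $E$ to $U_d$. Over $\bar K$ it is given by $w_i=(\zeta_i+\sqrt d)/(\zeta_i-\sqrt d)$, where the linear forms $\zeta_i$ are the conjugates of $z$. It identifies the open set where all $\zeta_i\ne\pm\sqrt d$ with the open set where all $w_i\neq1$. The latter meets $T_d$.

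The preimage of $T_d$ is defined by the vanishing of
$$N(z+\delta)-N(z-\delta)=2\delta\,(e_4+de_2+d^2).$$
This hypersurface contains none of the hyperplanes $\zeta_i=\pm\sqrt d$. So it is geometrically integral and birational to $T_d$. The coefficient of $z_0^4$ in $e_4+de_2+d^2$ is 5, so every component of $X_{a,b}$ dominates $\mathbb A^2$. ∎

**Proposition 2.2.** *Let $d\in K^*$. A complex variety whose generic fibre over $\mathbb A^2_{x,y}$ is birational to $T_d$ is retract rational over $\mathbb C$.*

*Proof.* Write $T=T_d$. We factor two coprime power maps of $T$ through $K$-rational tori.

The torus $Q_1=U_d$ is the Weil restriction from $E$ of an affine conic with a rational point, so it is $K$-rational. Let $i_1:T\to Q_1$ be the inclusion, and put $r_1(w)=w^5/N(w)$. Then $r_1$ maps $Q_1$ to $T$, and $r_1i_1$ is the fifth power map.

Let $K'$ be the splitting field of $(\theta^5+x\theta+y)(\theta^2-d)$ over $K$. Its Galois group lies in $S_5\times\mathbb Z/2$. Let $K''$ be the fixed field of a Sylow 5-subgroup, so that $n=[K'':K]$ is prime to 5.

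Over $K''$, the element $d$ is a square and $E\otimes K''$ is a cyclic extension of degree 5. By Hilbert's Theorem 90,
$$T_{K''}\cong(R_{E\otimes K''/K''}\mathbb G_m)/\mathbb G_m,$$
which is open in $\mathbb P^4_{K''}$. Hence $Q_2=R_{K''/K}(T_{K''})$ is $K$-rational. The natural inclusion $i_2:T\to Q_2$ and the norm $r_2:Q_2\to T$ compose to the $n$-th power map.

Choose integers with $5m_1+nm_2=1$. Put $Q=Q_1\times Q_2$, $i=(i_1,i_2)$ and $r=r_1^{m_1}r_2^{m_2}$. Then $ri=\mathrm{id}_T$.

The torus $Q$ has a dense open subset $V$ isomorphic to an open subset of some $\mathbb A^m_K$. After translating by a $K$-point, we may assume $1\in V$. The identity of the nonempty open set $T'=i^{-1}(V)$ then factors through $V\cap r^{-1}(T')$. Spreading out over an open subset of $\mathbb A^2$ gives a factorization through an open subset of $\mathbb A^{m+2}_{\mathbb C}$. ∎

This proves Theorem A(1).

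## 3. A multiplicative stable birational invariant

For an algebraically closed field $k$ of characteristic zero, let $\mathbb Z[\mathrm{SB}_k]$ be the free abelian group on the stable birational classes of $k$-varieties. It is a ring under products. We construct a ring homomorphism
$$\chi:\mathbb Z[\mathrm{SB}_{\mathbb C}]\longrightarrow\mathbb Z[h].$$

Put $\Lambda=\mathbb Z_{(5)}$, and write $\Gamma_F$ for the absolute Galois group of a field $F$ of characteristic zero. A *permutation module* is a module $\Lambda[\Omega]$, with $\Omega$ a finite continuous $\Gamma_F$-set. A module $M$ is *stably permutation* if $M\oplus\Pi\cong\Pi'$ for some permutation modules $\Pi,\Pi'$. We use the following fact twice.

(∗) The invariants of a permutation module under a closed normal subgroup form a permutation module for the quotient group. The orbit sums are a basis.

Let $V$ be a smooth projective, geometrically rationally connected $F$-variety. Then
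$$\mathcal P(V)=\operatorname{Pic}(V_{\bar F})\otimes\Lambda$$
is a free $\Lambda$-module of finite rank with an action of $\Gamma_F$. Call $V$ *good* if $\mathcal P(V)$ is stably permutation. The geometric Picard modules of stably $F$-birational smooth projective varieties become isomorphic after adding permutation modules [CTS2, Appendix 2.A]. So goodness is a stable $F$-birational invariant.

A smooth projective complex variety $Z$ has a maximal rationally connected fibration $Z\dashrightarrow R_Z$. Up to birational equivalence, it is the unique fibration with rationally connected general fibre and non-uniruled base ([Ko1, IV.5], [GHS]). Let $V_Z$ be a smooth projective model of its generic fibre, over $\mathbb C(R_Z)$. Set
$$\chi(Z)=\begin{cases}h^{\dim R_Z}&\text{if }V_Z\text{ is good},\\0&\text{otherwise.}\end{cases}$$
If $Z$ is rationally connected, the Galois group is trivial and $\chi(Z)=1$.

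**Lemma 3.1.** *This defines a ring homomorphism $\chi:\mathbb Z[\mathrm{SB}_{\mathbb C}]\to\mathbb Z[h]$.*

*Proof.* Replacing $Z$ by $Z\times\mathbb P^n$ leaves $R_Z$ unchanged and replaces $V_Z$ by $V_Z\times\mathbb P^n$. So $\chi(Z)$ depends only on the stable birational class of $Z$.

A product of non-uniruled varieties is not uniruled. Thus $R_{Z\times Z'}=R_Z\times R_{Z'}$. Let $F,F',F''$ be the function fields of $R_Z$, of $R_{Z'}$ and of their product. The map $\Gamma_{F''}\to\Gamma_F\times\Gamma_{F'}$ is surjective, because a product of irreducible complex covers is irreducible. Since $H^1(\mathcal O)=0$ for rationally connected varieties,
$$\mathcal P(V_{Z\times Z'})=\mathcal P(V_Z)\oplus\mathcal P(V_{Z'}),$$
with $\Gamma_{F''}$ acting through that map. If both summands are stably permutation, so is the sum.

Conversely, suppose the sum is stably permutation. Restrict to $H=\ker(\Gamma_{F''}\to\Gamma_{F'})$. This group acts trivially on the second summand, so $\mathcal P(V_Z)$ is stably permutation over $H$. Now take invariants under the kernel of the surjection $H\to\Gamma_F$. By (∗), $V_Z$ is good. By symmetry, so is $V_{Z'}$. ∎

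The next two lemmas compare the norm-one torus with the total space of its family of quadratic twists. In both, $A/F$ is a quintic field extension and the tori are those of §2.

**Lemma 3.2.** *If the Galois closure of $A/F$ has group $S_5$, a smooth projective compactification $V$ of $T_1$ is not good.*

*Proof.* Let $M=\Lambda^5/\Lambda(1,1,1,1,1)$. This is the character lattice of $T_1$ tensored with $\Lambda$. Taking divisors of characters gives an exact sequence
$$0\to M\to D\to\mathcal P(V)\to0,$$
where $D$ is the permutation module on the geometric boundary divisors.

Suppose $V$ is good. Adding a permutation module to the last two terms gives an exact sequence
$$0\to M\to\Pi_1\to\Pi_2\to0\tag{1}$$
with $\Pi_1,\Pi_2$ permutation modules. The kernel $\Gamma_0$ of $\Gamma_F\to S_5$ acts trivially on the torsion-free discrete module $M$, so $H^1(\Gamma_0,M)=0$. Taking $\Gamma_0$-invariants and using (∗), we may assume that (1) is a sequence of $\Lambda[S_5]$-modules.

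Let $C$ be the subgroup generated by a 5-cycle $\sigma$, and choose $\tau\in S_5$ with $\tau\sigma\tau^{-1}=\sigma^2$. We have $M^C=0$ and $H^1(C,\Pi_1)=0$. Tate cohomology therefore gives a $\tau$-equivariant exact sequence of $\mathbb F_5$-vector spaces
$$0\to\hat H^0(C,\Pi_1)\to\hat H^0(C,\Pi_2)\to H^1(C,M)\to0.$$
For a finite $S_5$-set $\Omega$ we have $\hat H^0(C,\Lambda[\Omega])=\mathbb F_5[\Omega^C]$, and $\tau$ permutes this basis. So $\tau$ has determinant $\pm1$ on the first two terms, and hence on the third.

On the other hand, $\Lambda^5$ is a free $\Lambda[C]$-module, so
$$H^1(C,M)\cong H^2(C,\Lambda)\cong\operatorname{Hom}(C,\mathbb Z/5).$$
On this line $\tau$ acts by $2^{-1}=3\neq\pm1$ in $\mathbb F_5$. This is a contradiction. ∎

**Lemma 3.3.** *Consider the five-dimensional $F$-variety formed by the tori $T_s$ as $s$ varies in $\mathbb G_{m,F}$. Its smooth projective models are geometrically rationally connected and good.*

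*Proof.* This variety is $(T_1\times\mathbb G_m)/\iota$, where $\iota(w,\delta)=(w^{-1},-\delta)$ and $s=\delta^2$. In particular it is geometrically unirational. It is birational to
$$V^\circ=\widetilde V/\iota,\qquad \widetilde V=(T_1\smallsetminus T_1[2])\times\mathbb A^1 .$$
The involution acts freely on $\widetilde V$, so $V^\circ$ is smooth.

The finite set $T_1[2]$ has codimension 4. Hence $\operatorname{Pic}(\widetilde V_{\bar F})=0$, and each unit on $\widetilde V_{\bar F}$ is a constant times a character of $T_1$. Since $\iota$ inverts characters, the units on $V^\circ_{\bar F}$ are constant. Taking norms along the étale double cover shows that $\operatorname{Pic}(V^\circ_{\bar F})$ is killed by 2.

Let $V$ be a smooth projective compactification of $V^\circ$, and let $\Omega$ be its set of geometric boundary divisors. Since the units are constant, the sequence
$$0\to\mathbb Z[\Omega]\to\operatorname{Pic}(V_{\bar F})\to\operatorname{Pic}(V^\circ_{\bar F})\to0$$
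is exact. As 2 is invertible in $\Lambda$, we get $\mathcal P(V)\cong\Lambda[\Omega]$. ∎

## 4. The sixfold is not stably rational

Let $\mathbb K=\bigcup_n\mathbb C((t^{1/n}))$, where $t$ is an indeterminate in this section. We use the following result.

**Theorem 4.1** (Nicaise–Shinder [NS]; see [NO1, Corollary 3.3.5]). *There is a ring homomorphism $\mathrm{Vol}:\mathbb Z[\mathrm{SB}_{\mathbb K}]\to\mathbb Z[\mathrm{SB}_{\mathbb C}]$ with the following property. Let $\mathcal X$ be a regular, flat, projective $\mathbb C[[t]]$-scheme whose special fibre $\sum_{i\in I}D_i$ is a reduced strict normal crossings divisor. Then*
$$\mathrm{Vol}[\mathcal X_{\mathbb K}]=\sum_{\emptyset\ne J\subset I}(-1)^{|J|-1}\Big[\bigcap_{j\in J}D_j\Big],$$
*where the class of a smooth scheme is the sum of the classes of its components.*

Put $u=y^2-x^3$. For $\lambda\ne0$, let $B_\lambda$ be the elliptic curve $u=\lambda$.

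**Lemma 4.2.** *For all but finitely many $\lambda$, the polynomial $\theta^5+x\theta+y$ has Galois group $S_5$ over $\mathbb C(B_\lambda)$.*

*Proof.* At infinity, $x$ and $y$ have valuations $-2$ and $-3$. By the Newton polygon, every root has valuation $-3/5$. So the polynomial is irreducible.

Its discriminant is
$$256x^5+3125y^4=256x^5+3125(x^3+\lambda)^2.$$
For $\lambda=0$ this equals $x^5(256+3125x)$, which has a simple root. So it has a simple root $x_0$ for all but finitely many $\lambda$.

If $\lambda\ne0$, then $x_0^3+\lambda\neq0$, since otherwise $x_0=0=\lambda$. Thus $x-x_0$ is a local parameter on $B_\lambda$ at the points over $x_0$, and the discriminant has a simple zero there. The inertia group at such a point is generated by a transposition. A transitive subgroup of $S_5$ containing a transposition is $S_5$. ∎

**Proposition 4.3.** *There are $\lambda,\mu\in\mathbb C^*$, with $\lambda$ transcendental, such that the $\mathbb K$-variety $X_{\lambda,\lambda-t/\mu}$ satisfies*
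$$\chi\big(\mathrm{Vol}[X_{\lambda,\lambda-t/\mu}]\big)=1+h.$$

*Proof.* **Step 1: an ambient sevenfold.** Let $S\subset\mathbb A^2$ be the open set where the discriminant of $\theta^5+x\theta+y$ is nonzero. The equations of $T_s$ define a torus scheme
$$W^\circ\to S\times\mathbb G_m,$$
where $s$ is the coordinate on $\mathbb G_m$. The variety $W^\circ$ is smooth and irreducible of dimension 7. By Hironaka's theorem, it has a smooth projective compactification $W$ on which $(u,s)$ extends to a morphism $W\to\mathbb P^1\times\mathbb P^1$.

Choose a general point $(\lambda,\mu)\in(\mathbb C^*)^2$. We may take $\lambda$ transcendental and satisfying Lemma 4.2. Put
$$D_1=\{u=\lambda\},\qquad D_2=\{s=\mu\},\qquad D_{12}=D_1\cap D_2 .$$
By generic smoothness, $u$ is smooth along $D_1$, $s$ is smooth along $D_2$, and $(u,s)$ is smooth along $D_{12}$.

Since $\dim(W\smallsetminus W^\circ)\le6$ and $(\lambda,\mu)$ is general, no component of these three fibres lies in $W\smallsetminus W^\circ$. Their intersections with $W^\circ$ are torus schemes over irreducible bases. So all three are irreducible.

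**Step 2: the degeneration.** Write $u=u_1/u_0$ and $s=s_1/s_0$. Define $\mathcal X\subset W\times\operatorname{Spec}\mathbb C[[t]]$ by
$$(u_1-\lambda u_0)(s_1-\mu s_0)=t\,u_0s_0 .$$
It is flat and projective, with special fibre $D_1+D_2$.

At points of the special fibre outside $D_{12}$, it is smooth over $\mathbb C[[t]]$. Along $D_{12}$ its equation is $(u-\lambda)(s-\mu)=t$, and $u-\lambda$, $s-\mu$ are part of a system of local coordinates on $W$. So $\mathcal X$ satisfies the hypotheses of Theorem 4.1.

The generic fibre is smooth. It is geometrically connected, because the special fibre is connected and reduced. It contains as an open subset the torus scheme over an open subset of $\mathbb A^2$ with twisting parameter
$$s=\mu+\frac t{u-\lambda}=\mu\,\frac{u-\lambda+t/\mu}{u-\lambda}.$$
Modulo squares, this is $(u-\lambda)(u-\lambda+t/\mu)$. By Lemma 2.1, applied over $\mathbb K$, the variety $\mathcal X_{\mathbb K}$ is birational to $X_{\lambda,\lambda-t/\mu}$. Therefore
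$$\mathrm{Vol}[X_{\lambda,\lambda-t/\mu}]=[D_1]+[D_2]-[D_{12}].$$

**Step 3: evaluating $\chi$.** Let $F=\mathbb C(B_\lambda)$.

- The generic fibre of $D_1\dashrightarrow B_\lambda$ is birational to the $F$-variety of Lemma 3.3. Since $B_\lambda$ is not uniruled, this is the maximal rationally connected fibration of $D_1$. So $\chi(D_1)=h$.
- The variety $D_2$ is retract rational by Proposition 2.2, hence rationally connected. So $\chi(D_2)=1$.
- The generic fibre of $D_{12}\dashrightarrow B_\lambda$ is birational to $T_\mu\cong T_1$ over $F$. This is again the maximal rationally connected fibration. By Lemmas 4.2 and 3.2, $\chi(D_{12})=0$.

The alternating sum is $1+h$. ∎

*Proof of Theorem A(2) and (3).* The fields $\mathbb C$ and $\mathbb K$ are algebraically closed, of characteristic zero, and of the cardinality of the continuum. The elements $\lambda$ and $\lambda-t/\mu$ are algebraically independent over $\mathbb Q$. So there is a field isomorphism $\mathbb C\cong\mathbb K$ with $a\mapsto\lambda$ and $b\mapsto\lambda-t/\mu$.

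It carries $X_{a,b}$ to $X_{\lambda,\lambda-t/\mu}$, because the equation has coefficients in $\mathbb Z[a,b]$. Composing with $\chi\circ\mathrm{Vol}$ gives a ring homomorphism
$$\psi:\mathbb Z[\mathrm{SB}_{\mathbb C}]\to\mathbb Z[h],\qquad\psi[X_{a,b}]=1+h.$$
If $X_{a,b}\times X'$ were stably rational, we would have $(1+h)\,\psi[X']=1$ in $\mathbb Z[h]$. This is impossible, which proves (2).

For (3), fix $i$. Choose the isomorphism so that $(a_i,b_i)\mapsto(\lambda,\lambda-t/\mu)$, while the other $a_j,b_j$ go to complex numbers algebraically independent over $\mathbb Q(\lambda)$. For $j\ne i$, the variety $X_{a_j,b_j}$ becomes the base change of a unirational complex variety. Theorem 4.1, applied to a constant family, gives $\psi[X_{a_j,b_j}]=1$. So $\psi$ sends the product to $(1+h)^{n_i}$, which determines $n_i$. ∎

## 5. The fourfold

### 5.1. Parametrizations of degrees 2 and 3

View $Y_t$ as a geometrically integral surface over $K_0=\mathbb C(p,q)$, and put $c=g(g^2-t^2)\in K_0^*$. It suffices to find extensions $K_2$ and $K_3$ of $K_0$, of degrees 2 and 3, that are purely transcendental over $\mathbb C$ and over which this surface is rational.

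Let $K_2=K_0(\sqrt\Delta)$. Since $(\sqrt\Delta+iq)(\sqrt\Delta-iq)=p^3$, we have $K_2=\mathbb C(p,\sqrt\Delta+iq)$. Over $K_2$ the equation becomes $y'z'=cP(x)P(x+t)$, which defines a rational surface.

Let $K_3=K_0(r)$ with $P(r)=0$. Then $q=(r^3-3pr)/2$. So $K_3=\mathbb C(p,r)$, and it has degree 3 over $K_0$. One checks that $4\Delta=(4p-r^2)(p-r^2)^2$, and hence
$$P(x)=(x-r)\left[\Big(x+\frac r2\Big)^2-\Delta\Big(\frac{\sqrt3}{p-r^2}\Big)^2\right].$$
The bracket is a norm from $K_3(x)(\sqrt\Delta)$ to $K_3(x)$, and so is its translate by $t$. Divide $y+z\sqrt\Delta$ by the two corresponding elements. This shows that the surface is $K_3$-birational to
$$y'^2-\Delta z'^2=c\,(x-r)(x+t-r).$$
This is a smooth quadric with the rational point $x=r$, $y'=z'=0$, so it is rational.

Resolving these parametrizations gives morphisms $f:Y'\to Y$ of degrees 2 and 3, with $Y'$ smooth, projective and rational. For any field $L\supset\mathbb C$, the identity $f_*f^*=\deg f$ shows that the degree-zero part of $CH_0(Y_L)$ is killed by both 2 and 3. So it vanishes. This proves Theorem B(1).

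### 5.2. Facts about R-equivalence

**(R1)** In characteristic zero, universal R-triviality is a birational invariant of smooth projective varieties [CTS1, Proposition 10]. A smooth projective $k$-variety $Z$ has this property if and only if its generic point is R-equivalent over $k(Z)$ to a $k$-point [KS, Theorem 8.5.1].

**(R2)** Let $\mathcal Z$ be projective over a discrete valuation ring $O$ with residue field $L$. Then R-equivalent points of $\mathcal Z(\operatorname{Frac}O)$ specialize to R-equivalent points of $\mathcal Z(L)$ (Kollár [Ko2], Madore [Ma]).

No smoothness is needed in (R2), and we recall why. A rational map $\mathbb P^1_O\dashrightarrow\mathcal Z$ is resolved by successively blowing up closed points. At each step, nonconstant maps from $\mathbb P^1_L$ to the special fibre lift, and the fibre over an $L$-point is a point or a $\mathbb P^1_L$. By induction, all $L$-points of the special fibre of the blown-up surface are R-equivalent.

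### 5.3. A model of the fourfold

By the hypothesis on $t$, the field $k_0=\mathbb Q(\sqrt t)$ has a discrete valuation ring $O_0$ in which $t$ lies in the maximal ideal and 6 is a unit. Put $s=g/t$ and divide $y$ and $z$ by $t^{3/2}$. Then $Y_t$ is given by
$$g=ts,\qquad y^2-\Delta z^2=(s^3-s)\,P(x)\,P(x+t).\tag{2}$$

Write $s=s_1/s_0$ and $x=x_1/x_0$, and put
$$G=s_0s_1(s_1^2-s_0^2),\qquad P(x_0,x_1)=x_0^3P(x_1/x_0).$$
Let $\mathbf P$ be the $\mathbb P^2$-bundle over $\mathbb P^1_s\times\mathbb P^1_x$ with fibre coordinates $[y:z:w]$ of bidegrees $(2,3)$, $(2,3)$, $(0,0)$. Over $O_0$, consider the closed subscheme of $\mathbb A^2_{p,q}\times\mathbf P$ given by
$$s_0\,g=t\,s_1,\qquad y^2-\Delta z^2=G\,P(x_0,x_1)\,P(x_0,x_1+tx_0)\,w^2.\tag{3}$$
Let $\mathcal Y$ be its schematic closure in $\mathbb P^2\times\mathbf P$. It is projective over $O_0$ and contains (2) as an open subscheme.

Over $k_0$, the scheme (3) is a flat conic bundle over $\mathbb A^2\times\mathbb P^1_x$ with smooth generic fibre. So the generic fibre of $\mathcal Y$ is geometrically integral, and it is a model of $Y_t$.

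### 5.4. R-equivalence on the special fibre

Let $\kappa$ be an algebraic closure of the residue field of $O_0$. Let $B\subset\mathbb P^2_\kappa$ be the elliptic curve $g=0$, and put $F=\kappa(B)$.

**Lemma 5.1.** *The element $\Delta$ is not a square in $F$, and $P$ has no root in $F$.*

*Proof.* On $B$ we have $\Delta=2p^3-1$. At its zeros $q^2=1/2\ne0$, so these zeros are simple.

A root $r\in F$ of $P$ would be integral over the affine coordinate ring of $B$, hence regular away from infinity. At infinity, $p$ and $q$ have poles of orders 2 and 3. The equation $r^3=3pr+2q$ then forces the pole of $r$ to have order at most 1. Since $B$ has genus one, $r$ is constant. This contradicts the linear independence of $1,p,q$ over $\kappa$. ∎

Let $V\to\mathbb P^1_F$ be the smooth projective Châtelet surface $y^2-\Delta z^2=Gw^2$. Its affine equation is $y^2-\Delta z^2=s^3-s$. Put $L=F(V)$, and let $\eta\in V(L)$ be the generic point. Consider the quaternion class
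$$\alpha=(\Delta,s)=(\Delta,s^2-1)=(\Delta,1-s^{-2})\in\operatorname{Br}(L).$$
This is the invariant of [CT, §3], written as a Brauer class.

**Lemma 5.2.** *The class $\alpha$ lies in $\operatorname{Br}(V)$. It vanishes at every point with $s=1$ or $s=\infty$, and $\alpha(\eta)\neq0$.*

*Proof.* At each point of $V$, one of $s$, $s^2-1$, $1-s^{-2}$ is a unit. So $\alpha$ is unramified. The first expression gives the vanishing at $s=1$, and the third gives it at $s=\infty$.

By Witt's theorem, the kernel of $\operatorname{Br}F(s)\to\operatorname{Br}(L)$ is $\{0,(\Delta,s^3-s)\}$. The class $(\Delta,s)$ is ramified at $s=0$, so it is nonzero. It is unramified at $s=1$, where $(\Delta,s^3-s)$ is ramified. So it is not in the kernel. ∎

Let $Z$ be the special fibre of $\mathcal Y$, base changed to $L$. Let $\beta\in B(L)$ be the point given by the inclusion $F\subset L$. The fibre $Z_\beta$ of $Z\to\mathbb P^2_L$ over $\beta$ is the hypersurface
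$$y^2-\Delta z^2=G\,P(x_0,x_1)^2\,w^2$$
in $\mathbf P_L$. On the open set $Z_\beta^\circ$ where $P(x_0,x_1)\ne0$, there is a morphism
$$\pi:Z_\beta^\circ\to V_L,\qquad(s,x,[y:z:w])\mapsto(s,[y:z:P(x_0,x_1)w]).$$

The field $F$ is algebraically closed in $L$. By Lemma 5.1, $P$ therefore has no zero in $\mathbb P^1(L)$, and
$$Z_\beta(L)=Z_\beta^\circ(L).\tag{4}$$
As in [CT], the locus where $\pi$ is undefined has no rational points.

**Proposition 5.3.** *The set $\Sigma=\{m\in Z_\beta(L):\alpha(\pi(m))\ne0\}$ is a union of R-equivalence classes of $Z(L)$.*

*Proof.* Let $\varphi:\mathbb P^1_L\to Z$ be a morphism with $\varphi(0)\in\Sigma$. We must show that $\varphi(\mathbb P^1(L))\subset\Sigma$.

The point $\varphi(0)$ lies over $\mathbb A^2$, and it has $s_0\ne0$ by Lemma 5.2. On the special fibre, the first equation of (3) reads $s_0g=0$. So $g\circ\varphi$ vanishes near $0$, and the composite $\mathbb P^1_L\to\mathbb P^2_L$ lands in $B_L$. Since $B$ has genus one, this composite is constant with value $\beta$. Thus $\varphi$ factors through $Z_\beta$.

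By (4), $\pi\circ\varphi$ is defined at every $L$-point of $\mathbb P^1_L$. It extends to a morphism $\mathbb P^1_L\to V_L$, because $V$ is projective. The pullback of $\alpha$ lies in $\operatorname{Br}(\mathbb P^1_L)=\operatorname{Br}(L)$. So it takes the same nonzero value at all $L$-points. ∎

In the chart (2), consider the following two $L$-points of $Z$. Both have $(p,q)=\beta$ and $x=0$:
$$m_0:\ (s,y,z)=(1,0,0),\qquad m_1:\ (s,y,z)=\big(s(\eta),\,P(0)y(\eta),\,P(0)z(\eta)\big).$$
By Lemma 5.2, $m_0\notin\Sigma$ and $m_1\in\Sigma$. Hence **$m_0$ and $m_1$ are not R-equivalent on $Z$.**

Both points lie in the smooth locus of $\mathcal Y$ over $O_0$. Indeed, at these points the first equation of (2) has $q$-derivative $2q\ne0$, and its derivatives in $s,x,y,z$ vanish. The second equation has nonzero $s$-derivative at $m_0$ and nonzero $y$-derivative at $m_1$. So the Jacobian has rank two.

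### 5.5. Proof of Theorem B(2)

Let $\widetilde Y\to\mathcal Y_{k_0}$ be a projective resolution that is an isomorphism over the smooth locus. Suppose that $Y$ is universally R-trivial. By (R1), the generic point of $\widetilde Y_{\mathbb C}$ is R-equivalent to a complex point.

This equivalence is given by finitely many rational maps $\widetilde Y_{\mathbb C}\times\mathbb P^1\dashrightarrow\widetilde Y_{\mathbb C}$ and equalities between their restrictions over $0$ and $\infty$. Spread these data out over a finitely generated $k_0$-algebra and specialize at a general closed point. We obtain such an equivalence over a finite extension $k_1$ of $k_0$. By (R1), $\widetilde Y_{k_1}$ is universally R-trivial.

Let $O_1$ be a discrete valuation ring of $k_1$ dominating $O_0$, and embed its residue field in $\kappa\subset L$. There is a complete discrete valuation ring $O$ dominating $O_1$ with residue field $L$ [Mat, Theorem 29.1].

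By Hensel's lemma, $m_0$ and $m_1$ lift to $O$-points of the smooth locus of $\mathcal Y$. These give two points of $\widetilde Y(\operatorname{Frac}O)$, which are R-equivalent because $\widetilde Y_{k_1}$ is universally R-trivial. Their images in $\mathcal Y(\operatorname{Frac}O)$ are then R-equivalent too. By (R2), $m_0$ and $m_1$ are R-equivalent on $Z$. This contradicts §5.4. ∎
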